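\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\me}{\stackrel{\mathrm{ME}}{\sim}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Prob}{Prob}

\title[Subdirect products and measure equivalence]{Presentations, subdirect
products of free groups and measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every ergodic measure equivalence between proper quotients of
finitely generated non-abelian free groups lifts to a measure equivalence
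between the free groups. The same holds for surface groups and elementarily
free groups. We use this to classify all subgroups of finite direct products
of free and surface groups up to measure equivalence, in terms of their
canonical quotients. In particular, two Mihailova fibre products
$F\times_QF$ and $F'\times_{Q'}F'$ are measure equivalent if and only if $Q$
and $Q'$ are.
\end{abstract}

\maketitle

\section{Introduction}
\noindent A \emph{coupling} of two countable groups is a non-null standard
$\sigma$-finite measure space on which they have commuting, free,
measure-preserving actions, each with a fundamental domain of finite measure.
Following Gromov~\cite{Gro93}, groups $G$ and $G'$ that admit a coupling are
called \emph{measure equivalent}, and we write $G\me G'$. See~\cite{Fur11} for
a survey.

Invariants that separate groups up to measure equivalence have been easier to
find than couplings. Gaboriau~\cite{Gab05} constructed couplings between free
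groups and certain amalgams of surface groups. Bridson, Tweedale and Wilton
built on this, using M.~Hall's theorem to pass to suitable finite covers.

\begin{theorem}[Bridson--Tweedale--Wilton~\cite{BTW}]\label{BTW}
A finitely generated group with the elementary theory of a non-abelian free
group is measure equivalent to the free group $F_2$.
\end{theorem}

Conley, Gaboriau, Marks and Tucker-Drob~\cite{CGMT} later showed that every
free probability-measure-preserving action of such a group is treeable. These
groups are limit groups, and limit groups are the building blocks of a much
larger class: a finitely generated group is residually free if and only if it
embeds in a direct product of finitely many limit groups~\cite{BMR}. This
paper is about the measure-equivalence classification of subgroups of such
products.

Even the subgroups of $F_2\times F_2$ are very complicated. An epimorphism
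from a free group $F$ to a group $Q$ defines the \emph{fibre product}
$F\times_QF$, which consists of the pairs of elements with the same image in
$Q$. It is finitely generated if $F$ is finitely generated and $Q$ is finitely
presented. Mihailova~\cite{Mih} used these groups to show that the membership
problem in $F_2\times F_2$ is unsolvable. There is a structure theory under
stronger finiteness hypotheses~\cite{BR,BHMS}, but we shall assume none.

The rigidity theorems of Monod--Shalom~\cite{MS} and Sako~\cite{Sak2} show
that a coupling of direct products of free groups must respect the factors. We
adapt Sako's argument to show that a coupling of fibre products induces a
coupling of the quotient groups. The main work lies in the converse direction.
Let $Q$ and $Q'$ be quotients of $G$ and $G'$. We say that a coupling $\Sigma$
of $G$ and $G'$ \emph{lies over} a coupling $\Omega$ of $Q$ and $Q'$ if there
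is a $(G\times G')$-equivariant map $\Sigma\to\Omega$ under which null sets
have null pre-images. Call a countable group \emph{admissible} if either it is
finitely generated and measure equivalent to $F_2$, or it is measure
equivalent to $F_\infty$. Non-abelian free groups, hyperbolic surface groups
and the elementarily free groups of theorem~\ref{BTW} are admissible.

\begin{letterthm}[Theorem~\ref{Lifting}]\label{A}
Let $\Gamma\me\Gamma'$ be admissible groups, with infinite normal subgroups
$N$ and $N'$. Over every ergodic coupling of $\Gamma/N$ and $\Gamma'/N'$ there
lies a coupling of $\Gamma$ and $\Gamma'$.
\end{letterthm}

There is no condition on the ranks of the groups or on the index of the given
coupling. In particular, every ergodic coupling of finitely generated groups
is the image of a coupling of $F_2$ with itself, provided the groups are
proper quotients of $F_2$, and in general it is the image of a self-coupling
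of some $F_r$.

We call a subgroup $P\subset\Gamma_1\times\dots\times\Gamma_n$ a \emph{full
subdirect product} if it projects onto each $\Gamma_i$ and each
$N_i=P\cap\Gamma_i$ is infinite. Then $N_i$ is normal in $\Gamma_i$, and we
write
\[
Q=P/(N_1\times\dots\times N_n),\qquad Q_i=\Gamma_i/N_i.
\]
Each $Q_i$ is a quotient of $Q$. We use the same notation, with primes, for a
second such group $P'$. Every subgroup of a finite direct product of countable
free groups and hyperbolic surface groups is virtually of the form
$P\times\Z^k$, with the $\Gamma_i$ admissible (lemma~\ref{Reduction}). So the
next theorem applies to all of these subgroups.

\begin{letterthm}[Theorem~\ref{Classification}]\label{B}
Let $P$ and $P'$ be full subdirect products of $n$ and $n'$ admissible groups,
and let $A$ and $A'$ be countable amenable groups. Then
$P\times A\me P'\times A'$ if and only if $n=n'$, the groups $A$ and $A'$ are
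both finite or both infinite and, after the factors are reordered:
\begin{enumerate}
\item $\Gamma_i\me\Gamma_i'$ for each $i$;
\item there is a coupling of $Q$ and $Q'$ which, for each $i$, lies over a
coupling of $Q_i$ and $Q_i'$.
\end{enumerate}
\end{letterthm}

When $n=2$ we have $Q\cong Q_1\cong Q_2$ and $P=\Gamma_1\times_Q\Gamma_2$, and
the answer is particularly simple.

\begin{letterthm}[Corollary~\ref{Two factors}]\label{C}
A subgroup of $F_2\times F_2$ is either measure equivalent to exactly one of
\[
1,\quad \Z,\quad F_2,\quad F_\infty,\quad F_2\times\Z,\quad F_\infty\times\Z,
\]
or else it is a full subdirect product $\Gamma_1\times_Q\Gamma_2$ of two
non-abelian free groups. Two groups of the latter kind are measure equivalent
if and only if they have the same number of finitely generated factors
$\Gamma_i$ and their quotients $Q$ are measure equivalent.
\end{letterthm}

Every countable group occurs as $Q$, so the reference to the quotients cannot
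be removed. The measure-equivalence classification of all countable groups
embeds in that of the subgroups of $F_2\times F_2$, and the classification of
finitely presented groups embeds in that of the finitely generated subgroups.
For example, by~\cite{Fur99} the fibre products over $\mathrm{SL}(d,\Z)$ with
$d\geq3$ are pairwise inequivalent, although each one contains $F_2\times F_2$
and is contained in it. On the other hand, the fibre products of finitely
generated non-abelian free groups over infinite amenable groups form a single
class. We also classify fibre products up to orbit equivalence
(theorem~\ref{Indices}), and give an application to surface bundles
(corollary~\ref{Bundles}).

Theorem~\ref{A} may be compared with Gasch\"utz's lemma on lifting generators
of finite groups, and with the work of Feldman, Sutherland and
Zimmer~\cite{FSZ} on normal subrelations of the hyperfinite relation. Its
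proof combines a measurable version of M.~Hall's theorem~\cite{Hall} with
edge-sliding, a technique familiar from the work of Gaboriau~\cite{Gab00} and
Hjorth~\cite{Hjo}.

Section~\ref{Treeings} establishes a normal form for treeings in the presence
of a normal subgroup. In section~\ref{ME} we prove theorem~\ref{A} and show
how couplings descend to quotients. Theorems~\ref{B} and~\ref{C} are proved in
section~\ref{Subdirect}. Section~\ref{Limit} explains which of the results
apply to products of arbitrary limit groups.

\section{Treeings}\label{Treeings}
\subsection{Relative treeings}
Throughout, sets and maps are Borel and null sets are ignored. A
\emph{relation} is a measure-preserving equivalence relation $R$ with
countable classes on a standard finite measure space $(X,\mu)$. It is
\emph{aperiodic} if its classes are infinite. A general reference
is~\cite{KM}.

If a space $U$ has a countable-to-one map to $X$, its \emph{mass} $|U|$ is the
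integral over $X$ of the number of pre-images. A \emph{family of edges} in $R$
is a space $T$ with two such maps, source and target, whose values on each
edge are $R$-equivalent. The mass of $T$ is the same for both maps, and does
not change if endpoints are moved within their $R$-classes. A partial
isomorphism whose graph lies in $R$ is regarded as a family of edges.

\begin{definition}
Let $E\subset R$ be a subrelation. A family of edges $T$ is a \emph{treeing of
$R$ relative to $E$} if, in each $R$-class, the graph whose vertices are the
$E$-classes and whose edges are given by $T$ is a tree. If $E$ is trivial then
$T$ is a \emph{treeing}. A group is \emph{treeable} if the orbit relation of
some free probability-measure-preserving action has a treeing.
\end{definition}

We write $\beta(\Gamma)$ for the first $\ell^2$-Betti number of $\Gamma$.

\begin{theorem}[Gaboriau~\cite{Gab00,Gab02}, Hjorth~\cite{Hjo}]\label{Facts}
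A countable group $\Gamma$ is non-amenable and treeable if and only if it is
measure equivalent to $F_2$ or to $F_\infty$. In the first case
$0<\beta(\Gamma)<\infty$, and in the second $\beta(\Gamma)=\infty$. Every
treeing of a free action of such a group on $(X,\mu)$ has mass
$(1+\beta(\Gamma))\mu(X)$. Every treeing of an aperiodic hyperfinite relation
has mass $\mu(X)$.
\end{theorem}

Since $\beta(\Gamma)>0$, every infinite normal subgroup of such a group is
non-amenable~\cite{CG}.

We shall modify relative treeings in three ways. Write $E\vee T$ for the
relation generated by $E$ and $T$.

\begin{lemma}\label{Moves}
Let $T$ be a treeing of $R$ relative to $E$.
\begin{enumerate}
\item \textbf{Restriction.} If $A\subset X$ meets every $E$-class then $R|_A$
has a treeing relative to $E|_A$ of mass $|T|$.
\item \textbf{Sliding.} Let $T=\Phi\sqcup T_1$, and let $T_1'$ be obtained
from $T_1$ by moving endpoints within their $(E\vee\Phi)$-classes. Then
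$\Phi\sqcup T_1'$ is a treeing of $R$ relative to $E$.
\item \textbf{Exchange.} Let $\Phi$ be a family of edges in $R-E$. Each of
them determines a non-empty reduced path of edges of $T$; suppose that no two
of these paths share an edge. Delete the first edge of each path from $T$, and
add $\Phi$. The result is a treeing of $R$ relative to $E$ of mass $|T|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), move each endpoint into $A$ within its $E$-class. In (2), the edges
of $\Phi$ form a forest on the $E$-classes. Collapsing its components gives
the same graph before and after the move, and this graph is a tree. In (3),
the ends of a deleted edge are joined by the new edge and the rest of its
path, so the new graph is connected. An embedded cycle in it would contain a
new edge. Replacing the new edges by their paths would give a closed path in a
tree that crosses some deleted edge exactly once, which is impossible.
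\end{proof}

We also need the following standard fact.

\begin{lemma}\label{Matching}
Let $E$ be a relation on $X$, and let $U$ and $V$ have countable-to-one maps
to $X$. Suppose either that $U$ and $V$ have the same finite mass over every
$E$-invariant set, or that $E$ is ergodic and aperiodic and
$|U|=|V|=\infty$. Then there is a bijection $U\to V$ such that corresponding
points have $E$-equivalent images.
\end{lemma}
\begin{proof}
In the first case take a partial bijection of this kind that is maximal up to
null sets. The unmatched parts of $U$ and $V$ lie over disjoint invariant sets
and have equal masses over every invariant set, so they are null. In the
second case, first cut $U$ and $V$ into pieces of mass one.
\end{proof}

\subsection{A measurable Hall theorem}
For the rest of this section, $\Gamma$ is a non-amenable treeable group, $N$
is an infinite normal subgroup and $Q=\Gamma/N$. When $\Gamma$ is free,
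M.~Hall's theorem makes any non-trivial element of $N$ primitive in a subgroup
of finite index. The next lemma is a substitute for this, and is modelled on
the covering-space proof of Hall's theorem~\cite{Sta}.

\begin{lemma}\label{Hall}
There are a free ergodic action of $\Gamma$ on a probability space $Z$, a
treeing $\mathcal T$ of its orbit relation, a subgraph
$\mathcal T_0\subset\mathcal T$ and a set $Z_0\subset Z$ of positive measure
such that:
\begin{enumerate}
\item $\mathcal T_0$ generates a hyperfinite relation, and every point of
$Z_0$ lies in an infinite component of $\mathcal T_0$;
\item two points of $Z_0$ in the same component of $\mathcal T_0$ lie in the
same $N$-orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a free action on a probability space $Z'$ with a treeing $\mathcal T'$,
and write $\mathcal T'$ as an increasing union of subgraphs $\mathcal T'_k$ of
bounded degree. Let $S_k$ be the relation generated by the pairs of points
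that lie in the same $N$-orbit and are joined in $\mathcal T'_k$ by a path of
length at most $k$. The $S_k$ increase to the orbit relation of $N$, which is
not hyperfinite. So we may fix $k$ such that the infinite classes of $S_k$
fill a set of positive measure.

By a \emph{hull} we mean the convex hull in $\mathcal T'$ of an infinite
$S_k$-class $C$, labelled by $C$. It lies in $\mathcal T'_k$, and each of its
vertices is within distance $k$ of $C$. Hence there is a bound $m$ on the
number of hulls through a point. For each $z\in Z'$ choose an injection $n_z$
from the set of hulls through $z$ to $\{1,\dots,m\}$. For each edge of
$\mathcal T'$, from $z$ to $z'$ say, choose a permutation of $\{1,\dots,m\}$
that takes $n_z(H)$ to $n_{z'}(H)$ for every hull $H$ containing the edge.
These are choices from finite sets, so they can be made in a Borel way.

As $\mathcal T'$ is a treeing, the permutations extend to a cocycle on the
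orbit relation. This defines a free measure-preserving action of $\Gamma$ on
$Z=Z'\times\{1,\dots,m\}$, and $\mathcal T'$ lifts to a treeing $\mathcal T$.
Each hull $H$ lifts to a subtree with vertices $(z,n_z(H))$, and these
subtrees are pairwise disjoint. Let $Z_0$ be the union of the corresponding
lifts of the classes $C$. Two points of $Z_0$ in the same subtree lie in the
same $N$-orbit.

It remains to find a hyperfinite spanning subgraph $\mathcal T_0$ of the union
of the subtrees, with infinite components. Given a spanning subgraph with
components of bounded size, join up a maximal Borel matching of adjacent
components, and then join each unmatched component to one adjacent matched
pair. The components still have bounded size, and the least size has at least
doubled. Start with no edges, iterate, and let $\mathcal T_0$ be the union.
Finally, pass to an ergodic component of $Z$ in which $Z_0$ has positive
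measure.
\end{proof}

\subsection{The normal form}
Fix $Z$ as in lemma~\ref{Hall}, and let $\bar Z$ be the space of ergodic
components of the action of $N$. It is an ergodic probability $Q$-space. For
$\bar z\in\bar Z$, let $h(\bar z)$ be the measure of $Z_0$ in the component
$\bar z$. The function $h$ is not almost everywhere zero.

The next proposition says that any generating system of the correct mass for
an orbit relation of $Q$ can be lifted to a treeing for $\Gamma$.

\begin{proposition}\label{Normal form}
Let $Q$ act freely and ergodically on a finite measure space $(\bar Y,\nu)$,
preserving $\nu$, and let $\bar Y\to\bar Z$ be an equivariant map that
preserves measure up to a constant. Let $Y\subset\bar Y$ be a set of positive
measure on which $h\geq\delta>0$. Suppose that the restriction to $Y$ of the
orbit relation is generated by partial isomorphisms $(\theta_j)_{j\geq0}$,
where $\theta_0=\theta_1=\mathrm{id}_Y$ and
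\begin{equation}\label{Mass}
\delta\sum_{j\geq1}\nu(\dom\theta_j)=\beta(\Gamma)\,\nu(\bar Y).
\end{equation}
Then there are
\begin{enumerate}
\item a free ergodic action of $\Gamma$ on a space $(X,\mu)$, with orbit
relation $R$, and an equivariant measure-preserving map $\pi:X\to\bar Y$;
\item a set $A\subset\pi^{-1}(Y)$ of conditional measure $\delta$ in each
fibre over $Y$;
\item a treeing of $R|_A$ that consists of isomorphisms
\[
\psi_j:A\cap\pi^{-1}(\dom\theta_j)\to A\cap\pi^{-1}(\ran\theta_j)
\qquad(j\geq0)
\]
with $\pi\psi_j=\theta_j\pi$.
\end{enumerate}
\end{proposition}
Both sides of~\eqref{Mass} may be infinite, and the $\theta_j$ may be empty or
repeated.
\begin{proof}
Let $X_0=\bar Y\times_{\bar Z}Z$ with the relative product measure, and let
$X=X_0\times[0,1]^\Gamma$, where $\Gamma$ acts on the last factor by the
Bernoulli shift. The shift is mixing, so $N$ acts ergodically on the fibres of
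$\pi$, and hence $\Gamma$ acts ergodically on $X$. As $Q$ acts freely on
$\bar Y$, two $R$-equivalent points lie in the same $N$-orbit if and only if
they lie in the same fibre. Pull back $\mathcal T$, $\mathcal T_0$ and $Z_0$
to $X_0$ and $X$.

\emph{Step 1: the edge $\psi_0$.} All choices in this step are made in $X_0$
and pulled back to $X$. The fibres of $X_0\to\bar Y$ have no atoms, since the
infinite group $N$ acts freely on them. So we can choose $A$ as in (2) inside
the pre-image of $Z_0$. Let $D$ be the union of the components of
$\mathcal T_0$ that meet $A$. Add to these components, for each point outside
$D$, the first edge of a shortest $\mathcal T$-path from that point to $D$.
Let $E$ be the relation generated by the resulting forest.

The set $A$ meets every $E$-class, and does so in an infinite set because the
measure is finite and invariant. By lemma~\ref{Hall}, $E|_A$ is hyperfinite
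and its classes lie in fibres of $\pi$. So $E|_A$ is generated by one
aperiodic automorphism $\psi_0$ of $A$, and $\pi\psi_0=\pi$. The relation $E$
is also aperiodic and hyperfinite. By theorem~\ref{Facts}, the remaining edges
of $\mathcal T$ have mass $\beta(\Gamma)\nu(\bar Y)$, and they form a treeing
relative to $E$. By restriction, $R|_A$ has a treeing $T$ relative to $E|_A$
with
\[
|T|=\beta(\Gamma)\nu(\bar Y).
\]
From now on we work in $A$, and write $R$ and $E$ for the restricted
relations.

\emph{Step 2: a small part of each $\psi_j$.} A \emph{candidate} is a triple
$(j,x,x')$ with $j\geq1$, $(x,x')\in R-E$, $\pi(x)\in\dom\theta_j$ and
$\pi(x')=\theta_j\pi(x)$. Its \emph{support} is the finite set consisting of
$x$, $x'$ and the edges of the reduced $T$-path between their $E$-classes. The
space of candidates is $\sigma$-finite. So there is a function $p$ on it, with
values in $(0,\frac12]$ and pulled back from $X_0$, whose product with the
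size of the support is integrable. By invariance of the measure, for almost
every point of $A$ or edge of $T$, the sum of $p$ over the candidates whose
supports contain it is finite.

Use the Bernoulli coordinate to mark each candidate with probability $p$,
independently given the point of $X_0$. Let $\Phi$ be the family of marked
candidates whose supports meet the support of no other marked candidate. Then
$|\Phi|<\infty$. By the finiteness just noted,
\begin{itemize}
\item[$(*)$] given the point of $X_0$, each candidate belongs to $\Phi$ with
positive probability.
\end{itemize}
The members of $\Phi$ with first entry $j$ define a partial isomorphism
$\varphi_j$ with $\pi\varphi_j=\theta_j\pi$. By exchange, $R$ has a treeing
$\Phi\sqcup T_1$ relative to $E$, with $|T_1|=|T|-|\Phi|$.

\emph{Step 3: ergodicity.} We claim that every bounded function $f$ that is
invariant under $E_1=E\vee\varphi_1$ factors through $\pi$. For each $x$, the
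elements of $\Gamma$ that carry $x$ to the points $\psi_0^k(x)$ are distinct,
and depend only on the image of $x$ in $X_0$. Since the shift is mixing,
$\langle f_1\circ\psi_0^k,f_1\rangle\to0$ whenever $f_1$ has zero conditional
expectation over $X_0$. So the $\psi_0$-invariant function $f$ is pulled back
from $X_0$. Now $(*)$, with $j=1$, shows that $f$ takes the same value at any
two points of $A$ in the same $N$-orbit. As $N$ is ergodic on fibres, the
claim follows.

Next, $\pi$ maps each class of $E_2=E\vee\Phi$ onto a class of the orbit
relation on $Y$. Indeed, suppose that $\theta_j(y)\neq y$. Since $N$ is
ergodic on fibres, each point of $A$ over $y$ is $R$-equivalent to a point of
$A$ over $\theta_j(y)$, and the two points are not $E$-equivalent. By $(*)$,
$\dom\varphi_j$ has positive measure in the fibre over $y$, and so
$\ran\varphi_j$ has positive measure in the fibre over $\theta_j(y)$. By the
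claim, these sets meet every $E_1$-class in their fibres. So the image of an
$E_2$-class is closed under each $\theta_j^{\pm1}$, as required. Together with
the claim, this shows that $E_2$ is ergodic.

\emph{Step 4: the rest of each $\psi_j$.} For $j\geq1$ put
\[
U_j=(A\cap\pi^{-1}\dom\theta_j)-\dom\varphi_j,\qquad
V_j=(A\cap\pi^{-1}\ran\theta_j)-\ran\varphi_j.
\]
By~\eqref{Mass} we have $\sum_j\mu(U_j)=|T|-|\Phi|=|T_1|$. We now slide the
edges of $T_1$ three times, always within $E_2$-classes.

First, apply lemma~\ref{Matching} to the ergodic relation $E_2$. It lets us
index $T_1$ by $\bigsqcup_jU_j$ and move the source of the edge indexed by
$x\in U_j$ to $x$. Second, use step~3 to move the target of this edge into the
fibre over $\theta_j\pi(x)$.

Fix $j$ and a subset $Y_1\subset\dom\theta_j$. An edge indexed by $U_j$ now
has its source over $Y_1$ if and only if it has its target over
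$\theta_j(Y_1)$. The same is true of the edges of $\varphi_j$. Therefore the
mass of the targets over $\theta_j(Y_1)$ of the edges indexed by $U_j$ is
\[
\delta\nu(Y_1)-\mu(\dom\varphi_j\cap\pi^{-1}Y_1)
=\mu(V_j\cap\pi^{-1}\theta_jY_1).
\]
The $E_1$-invariant sets are unions of fibres. So lemma~\ref{Matching}, applied
to $E_1$, provides a third slide, within fibres, after which these edges
define a bijection $U_j\to V_j$. Let $\psi_j$ be the union of this bijection
and $\varphi_j$.

By lemma~\ref{Moves}, the family $(\psi_j)_{j\geq1}$ is a treeing of $R$
relative to $E$. Since $\psi_0$ is a treeing of $E$, the family
$(\psi_j)_{j\geq0}$ is a treeing of $R$.
\end{proof}

\section{Measure equivalence}\label{ME}
\noindent We now apply the normal form to both sides of a coupling, using the
same generating system on each side.

\subsection{Couplings and fibre products}
We write $m$ for the measure on any coupling. For a coupling $\Sigma$ of $G$
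and $G'$, the measure of a fundamental domain for $G$ is denoted by
$m(\Sigma/G)$, and the \emph{index} is
$\iota(\Sigma)=m(\Sigma/G)/m(\Sigma/G')$. The coupling is \emph{ergodic} if
$G\times G'$ acts ergodically. Its ergodic components correspond to those of
the action of $G$ on the finite measure space $\Sigma/G'$, and they are again
couplings.

\begin{lemma}\label{Fibres}
Suppose that a coupling $\Sigma$ of $G$ and $G'$ lies over a coupling $\Omega$
of $Q=G/N$ and $Q'=G'/N'$.
\begin{enumerate}
\item Almost every ergodic component of $\Sigma$ lies over an ergodic
component of $\Omega$.
\item There is an equivariant family of $\sigma$-finite measures $m_\omega$ on
the fibres whose integral over $\Omega$ is the measure of $\Sigma$. If
$\Omega$ is ergodic and $D$ is a fundamental domain for $N$ in $\Sigma$, then
$m_\omega(D)=m(\Sigma/G)/m(\Omega/Q)$ for almost every $\omega$.
\item If $\Sigma$ and $\Omega$ are ergodic then every
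$(N\times N')$-invariant set $V\subset\Sigma$ satisfies
$m(V/N)=\lambda\,m(V/N')$, where $\lambda=\iota(\Sigma)/\iota(\Omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply the ergodic decomposition to the equivariant map
$\Sigma/G'\to\Omega/Q'$ between spaces with finite invariant measures. For
(2), disintegrate an equivalent finite measure and multiply by the appropriate
densities. The $m_\omega$ are unique, and hence equivariant. The number
$m_\omega(D)$ does not depend on $D$, so it is an invariant function of
$\omega$, and is constant. The part of $D$ above a fundamental domain for $Q$
is a fundamental domain for $G$, and this gives the value. In (3), the two
sides are invariant measures on the $\sigma$-algebra of
$(N\times N')$-invariant sets, with the same null sets. They are
$\sigma$-finite by (2), so they are proportional by ergodicity. To find the
constant, take for $V$ the pre-image of a set of finite positive measure in
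$\Omega$.
\end{proof}

\begin{lemma}\label{Fibre product}
For $i=1,2$ let $\Sigma_i$ be a coupling of $G_i$ and $G_i'$. Suppose that
both lie over the same ergodic coupling $\Omega$ of $Q$ and $Q'$. Then there
is a coupling of $G_1\times_QG_2$ and $G_1'\times_{Q'}G_2'$ that lies over
$\Sigma_1$ and over $\Sigma_2$.
\end{lemma}
\begin{proof}
Give $\Sigma_1\times_\Omega\Sigma_2$ the measure
$\int m_{1,\omega}\times m_{2,\omega}\,dm(\omega)$. The two fibre products act
on this space, the actions commute and preserve the measure, and both
projections pull null sets back to null sets. Let $D_1\subset\Sigma_1$ be a
fundamental domain for $G_1$, and let $D_2\subset\Sigma_2$ be one for the
kernel of $G_2\to Q$. Then $D_1\times_\Omega D_2$ is a fundamental domain for
$G_1\times_QG_2$, and its measure is finite and positive by
lemma~\ref{Fibres}. The same argument applies to $G_1'\times_{Q'}G_2'$.
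\end{proof}

\subsection{Lifting a coupling}
\begin{theorem}\label{Lifting}
Let $\Gamma\me\Gamma'$ be admissible groups, with infinite normal subgroups
$N$ and $N'$. Over every ergodic coupling $\Omega$ of $Q=\Gamma/N$ and
$Q'=\Gamma'/N'$ there lies a coupling of $\Gamma$ and $\Gamma'$.
\end{theorem}
\begin{proof}
Take $\bar Z,h$ for $(\Gamma,N)$ and $\bar Z',h'$ for $(\Gamma',N')$ as in
section~\ref{Treeings}. Let $B$ be a probability space with a free
measure-preserving action of $Q\times Q'$. By lemma~\ref{Fibres} we may
replace $\Omega$ by a typical ergodic component of
$\Omega\times\bar Z\times\bar Z'\times B$. Then $Q\times Q'$ acts freely on
$\Omega$. So $Q$ acts freely and ergodically on $\bar Y=\Omega/Q'$, and $Q'$
acts freely and ergodically on $\bar Y'=\Omega/Q$. Because $\bar Z$ and
$\bar Z'$ are ergodic, the maps $\bar Y\to\bar Z$ and $\bar Y'\to\bar Z'$
preserve measure up to constants.

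For small $\delta_0>0$, the subsets $\{h\geq\delta_0\}$ and
$\{h'\geq\delta_0\}$ of $\Omega$ are not null. The first is $Q'$-invariant and
the second is $Q$-invariant, so by ergodicity their intersection is not null.
Choose in it a set $Y$ of positive measure that injects into both $\bar Y$ and
$\bar Y'$. The orbit relations of $Q$ on $\bar Y$, of $Q'$ on $\bar Y'$ and of
$Q\times Q'$ on $\Omega$ induce the same relation on $Y$. Choose generators
$(\theta_j)_{j\geq0}$ for it with $\theta_0=\theta_1=\mathrm{id}_Y$, and put
$C=\sum_{j\geq1}m(\dom\theta_j)$.

Suppose first that $\Gamma$ and $\Gamma'$ are measure equivalent to $F_2$.
Then $Q$ is finitely generated. A restriction of an ergodic relation of finite
cost has finite cost~\cite{Gab00}, so we can take $C$ to be finite. By adding
copies of the identity we can make $C$ so large that
\[
\delta=\beta(\Gamma)\,m(\bar Y)/C\quad\text{and}\quad
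\delta'=\beta(\Gamma')\,m(\bar Y')/C
\]
are at most $\delta_0$. If instead the groups are measure equivalent to
$F_\infty$, add infinitely many copies of the identity and take
$\delta=\delta'=\delta_0$. In either case proposition~\ref{Normal form}
applies on both sides. It gives $X,\pi,A,\psi_j$ and $X',\pi',A',\psi_j'$.

Let $W=A\times_YA'$, with the relative product measure. The maps $\psi_j$ and
$\psi_j'$ cover $\theta_j$ and preserve the conditional measures. So the maps
$\psi_j\times\psi_j'$ are measure-preserving partial isomorphisms of $W$. Let
$S$ be the relation that they generate. A point of $W$, $A$ or $A'$ over $y$
has an outgoing edge labelled $j$ exactly when $y\in\dom\theta_j$, and an
incoming one exactly when $y\in\ran\theta_j$. The projections $W\to A$ and
$W\to A'$ are therefore covering maps of graphs. As their targets are forests,
each projection maps every $S$-class bijectively onto a class of the
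restricted orbit relation.

Define an equivalence relation on $\Gamma\times\Gamma'\times W$ by declaring
$(g,g',(x,x'))$ and $(g_1,g_1',(x_1,x_1'))$ to be equivalent when
\[
(x,x')\mathrel{S}(x_1,x_1'),\qquad gx=g_1x_1,\qquad g'x'=g_1'x_1'.
\]
This relation preserves the product measure, and is invariant under left
multiplication by $\Gamma\times\Gamma'$. By ergodicity there is a set
$D\subset\Gamma\times A$ that is mapped bijectively onto $X$ by
$(g,x)\mapsto gx$. By the previous paragraph, the points with $(g,x)\in D$
form a transversal. So the quotient $\Sigma$ is a standard measure space with
a measure-preserving action of $\Gamma\times\Gamma'$. The group $\Gamma'$ acts
freely, and the points with $(g,x)\in D$ and $g'=1$ form a fundamental domain
of measure $\delta'\mu(X)<\infty$. By symmetry $\Gamma$ also acts freely with
a fundamental domain of finite measure. Thus $\Sigma$ is a coupling.

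Finally, send $(g,g',(x,x'))$ to $(gN,g'N')\,y\in\Omega$, where $y\in Y$ is
the common image of $x$ and $x'$. Two equivalent points have images in the
same $(Q\times Q')$-orbit, and these images agree both in $\Omega/Q'$ and in
$\Omega/Q$. As $Q\times Q'$ acts freely, they are equal. We obtain an
equivariant map $\Sigma\to\Omega$. It pulls null sets back to null sets
because $W\to Y$ does.
\end{proof}

\begin{corollary}\label{Bundles}
Let $\Gamma\me\Gamma'$ be admissible groups that map onto the same group $Q$
with infinite kernels. Then $H\times_Q\Gamma\me H\times_Q\Gamma'$ for every
countable group $H$ that maps onto $Q$.
\end{corollary}
\begin{proof}
The coupling of $H$ with itself by left and right multiplication lies over the
corresponding coupling of $Q$. Apply theorem~\ref{Lifting} and
lemma~\ref{Fibre product}.
\end{proof}

For example, fix a closed hyperbolic surface $M$, and consider $M$-bundles
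over compact connected surfaces of negative Euler characteristic. The
fundamental group of such a bundle is $H\times_Q\Gamma$, where $\Gamma$ is the
fundamental group of the base, $Q\subset\mathrm{Out}(\pi_1M)$ is the monodromy
group and $H$ is its pre-image in $\mathrm{Aut}(\pi_1M)$. So, among bundles
whose monodromy is not injective, the measure-equivalence class depends only
on the monodromy group.

\subsection{Descending to a quotient}
Fix an ergodic coupling $\Sigma$ of $G$ and $G'$, and put $X=\Sigma/G'$. A
choice of fundamental domain identifies $\Sigma$ with $X\times G'$. The group
$G'$ acts by right multiplication, and $G$ acts by
$g(x,g')=(gx,\alpha(g,x)g')$ for a cocycle $\alpha:G\times X\to G'$.

\begin{lemma}\label{Tight}
Let $L$ and $L'$ be normal subgroups of $G$ and $G'$, and let $\bar\alpha$ be
the image of $\alpha$ in $G'/L'$. The following are equivalent.
\begin{enumerate}
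\item For every $\epsilon>0$ there is a finite set $K\subset G'/L'$ such that
$m\{x:\bar\alpha(g,x)\notin K\}<\epsilon$ for all $g\in L$.
\item There is no sequence $g_k\in L$ such that
$\bar\alpha(g_k,\cdot)\to\infty$ in measure.
\item The space $\Sigma/L'$ is a countable union of $L$-invariant sets of
finite measure.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly (1) implies (2). Given (2), there are a finite set $K$ and
$\epsilon>0$ such that
$\langle g1_{X\times\{1\}},1_{X\times K}\rangle\geq\epsilon$ in
$L^2(\Sigma/L')$ for all $g\in L$. The vector of least norm in the closed
convex hull of the $g1_{X\times\{1\}}$ is then non-zero and $L$-invariant. One
of its superlevel sets is $L$-invariant and has finite positive measure. As
$L$ is normal, the same holds for the translates of this set under
$G\times G'$, and these cover $\Sigma/L'$. This gives (3). Given (3), the set
$X\times\{1\}$ is contained, up to measure $\epsilon/3$, in an $L$-invariant
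set of finite measure. That set is contained, up to measure $\epsilon/3$, in
some $X\times K$. This gives (1).
\end{proof}

Write $L\prec L'$ when these conditions hold. Define $L'\prec L$ by exchanging
the roles of the groups, and write $L\asymp L'$ when both hold.

\begin{lemma}\label{Descent}
All subgroups in this lemma are normal.
\begin{enumerate}
\item If $L\prec L'$ and $M\prec M'$ then $L\cap M\prec L'\cap M'$ and
$LM\prec L'M'$.
\item If $L\prec L'$ and $L'\prec M$ then $L$ has finite image in $G/M$.
\item Suppose that $L\asymp L'$, and let $\Sigma_L$ be the space of ergodic
components of the action of $L\times L'$ on $\Sigma$. Let $B$ be a probability
space with a free measure-preserving action of $G/L\times G'/L'$. Then
$\Sigma_L\times B$ is a coupling of $G/L$ and $G'/L'$, and $\Sigma\times B$
lies over it.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the first condition of lemma~\ref{Tight}. For
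intersections, use the embedding of $G'/(L'\cap M')$ in $G'/L'\times G'/M'$.
For products, use the cocycle identity.

For (2), choose an $(L\times L')$-invariant set $V$ with $m(V/L')<\infty$ and
an $(M\times L')$-invariant set $U$ with $m(U/M)<\infty$, such that $U\cap V$
is not null. The positive number $m((gU\cap V)/L')$ does not depend on
$g\in L$. Suppose that the elements $g_k\in L$ are distinct modulo $M$. As
$G/M$ has a fundamental domain in $\Sigma/M$, the sets $g_kU$ meet any given
subset of $\Sigma$ of finite measure in sets whose measures tend to zero.
Taking a fundamental domain for $L'$ in $V$ gives a contradiction.

For (3), the measures on $\Sigma/L'$ and $\Sigma/L$ push forward to invariant
measures on $\Sigma_L$ with the same null sets. They are $\sigma$-finite by
lemma~\ref{Tight}, and so proportional by ergodicity. Let $f$ be the
conditional expectation on $\Sigma_L$ of the function $1_{X\times\{1\}}$ on
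$\Sigma/L'$. Then $f\geq0$ is integrable, and its translates under $G'/L'$ sum
to $1$. On each $(G'/L')$-orbit in $\Sigma_L\times B$, the function $f$ attains
its maximum on a finite set. Choosing a point from each such set gives a
fundamental domain for this free action, of measure $\int f$. The same
argument applies to $G/L$.
\end{proof}

\section{Subdirect products}\label{Subdirect}
\subsection{Rigidity}
A group $\Gamma$ belongs to Ozawa's class $\mathcal S$ if it is exact and
there is a map $\eta:\Gamma\to\Prob(\Gamma)$ such that
\begin{equation}\label{Biexact}
\lim_{g\to\infty}\|\eta(sgt)-s\,\eta(g)\|_1=0\qquad\text{for all }
s,t\in\Gamma.
\end{equation}
Countable free groups belong to $\mathcal S$ \cite[chapter~15]{BO}, and
Sako~\cite{Sak1} proved that $\mathcal S$ is closed under measure equivalence.
So admissible groups belong to $\mathcal S$. The use of~\eqref{Biexact} in the
next proof follows Sako's treatment of direct products~\cite{Sak2}.

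\begin{proposition}\label{Rigidity}
Let $P$ and $P'$ be full subdirect products of $n$ and $n'$ groups in
$\mathcal S$, with all the $N_i$ and $N_j'$ non-amenable. Let $A$ and $A'$ be
amenable, and let $\Sigma$ be an ergodic coupling of $G=P\times A$ and
$G'=P'\times A'$. Write $L_i$ and $L_j'$ for the kernels of $G\to\Gamma_i$ and
$G'\to\Gamma_j'$. Then $n=n'$ and, after reordering, $L_i\asymp L_i'$ for each
$i$.
\end{proposition}
\begin{proof}
Fix $i$. We claim that $L_i\prec L_j'$ for some $j$. Suppose not, and let
$\alpha_j$ be the image of $\alpha$ in $\Gamma_j'$. For each $j$ there is a
sequence $b_k\in L_i$ with $\alpha_j(b_k,\cdot)\to\infty$ in measure. Every
$a\in N_i$ commutes with $b_k$, so
\[
\alpha_j(b_k,ax)^{-1}=\alpha_j(a,x)\,\alpha_j(b_k,x)^{-1}\,
\alpha_j(a,b_kx)^{-1}.
\]
The distribution of $\alpha_j(a,b_kx)$ does not depend on $k$. Take $\eta$ as
in~\eqref{Biexact} for $\Gamma_j'$, and put
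$\xi_{j,k}(x)=\eta(\alpha_j(b_k,x)^{-1})$. It follows that
\[
\int_X\|\xi_{j,k}(ax)-\alpha_j(a,x)\,\xi_{j,k}(x)\|_1\,dx\to0
\qquad\text{for all }a\in N_i.
\]
Form the product of the measures $\xi_{j,k}(x)$ over all $j$ with the uniform
measure on the $k$th set of a F{\o}lner sequence for $A'$. Push this product
forward by a map $\prod_j\Gamma_j'\times A'\to G'$ that is equivariant for
left multiplication by $G'$. We obtain maps $\xi_k:X\to\Prob(G')$ with the
same asymptotic equivariance for $\alpha$. Regarded as functions on
$\Sigma=X\times G'$, they are non-negative, have constant positive integral,
and are almost $N_i$-invariant in $L^1(\Sigma)$. Since $N_i$ has a fundamental
domain in $\Sigma$, they push forward to almost invariant measures on $N_i$.
So $N_i$ is amenable, and this contradiction proves the claim.

By symmetry there are maps $\sigma$ and $\tau$ with
$L_i\prec L'_{\sigma(i)}$ and $L_j'\prec L_{\tau(j)}$. By lemma~\ref{Descent},
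$L_i$ has finite image in $\Gamma_{\tau\sigma(i)}$. For $k\neq i$ the image of
$L_i$ in $\Gamma_k$ contains the infinite group $N_k$. So $\tau\sigma$ is the
identity, and likewise $\sigma\tau$.
\end{proof}

\subsection{The classification}
\begin{theorem}\label{Classification}
Let $P$ and $P'$ be full subdirect products of $n$ and $n'$ admissible groups,
and let $A$ and $A'$ be countable amenable groups. Then
$P\times A\me P'\times A'$ if and only if $n=n'$, the groups $A$ and $A'$ are
both finite or both infinite and, after the factors are reordered:
\begin{enumerate}
\item $\Gamma_i\me\Gamma_i'$ for each $i$;
\item there is a coupling $\Omega$ of $Q$ and $Q'$ which, for each $i$, lies
over a coupling $\Omega_i$ of $Q_i$ and $Q_i'$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that the conditions hold. By lemma~\ref{Fibres} we may assume that
$\Omega$ and the $\Omega_i$ are ergodic. Theorem~\ref{Lifting} gives a
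coupling $\Sigma_i$ of $\Gamma_i$ and $\Gamma_i'$ that lies over $\Omega_i$.
Define
\[
P_0=Q,\qquad P_i=P_{i-1}\times_{Q_i}\Gamma_i,
\]
where $P_{i-1}$ maps to $Q_i$ through $Q$, and define $P_i'$ similarly. As $P$
is the full pre-image of $Q\subset\prod_iQ_i$, we have $P_n\cong P$. Suppose
that a coupling of $P_{i-1}$ and $P_{i-1}'$ lies over $\Omega$. Then it lies
over $\Omega_i$, and lemma~\ref{Fibre product} gives a coupling of $P_i$ and
$P_i'$ that lies over $\Omega$. By induction $P\me P'$. Also $A\me A'$, by
Ornstein and Weiss~\cite{OW}. The product of the two couplings is the required
one.

Conversely, let $\Sigma$ be an ergodic coupling of $G=P\times A$ and
$G'=P'\times A'$. By proposition~\ref{Rigidity} we have $n=n'$, and we may
assume that $L_i\asymp L_i'$. The following subgroups are obtained from the
$L_i$ by taking intersections and products:
\[
A=\bigcap_kL_k,\qquad N_iA=\bigcap_{k\neq i}L_k,\qquad
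K=N_1\cdots N_nA,\qquad K_i=L_iK.
\]
By lemma~\ref{Descent}(1), each is related by $\asymp$ to its primed
counterpart. If $A'$ is finite then $A\prec A'\prec1$, so $A$ is finite by
lemma~\ref{Descent}(2); the reverse implication is symmetric. We have
$G/L_i=\Gamma_i$, $G/K=Q$ and $G/K_i=Q_i$. So lemma~\ref{Descent}(3) gives
(1). It also gives (2), with
\[
\Omega=\Sigma_K\times B\times B_1\times\dots\times B_n,\qquad
\Omega_i=\Sigma_{K_i}\times B_i,
\]
where $B$ and $B_i$ are probability spaces with free measure-preserving
actions of $Q\times Q'$ and $Q_i\times Q_i'$.
\end{proof}

The following familiar reduction shows how widely the theorem applies.

\begin{lemma}\label{Reduction}
Let $G$ be a subgroup of a finite direct product of countable free groups and
hyperbolic surface groups, or a finitely generated subgroup of a finite direct
product of elementarily free groups. Then $G$ has a finite-index subgroup
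$P\times\Z^k$, where $P$ is a full subdirect product of $n\geq0$ admissible
groups.
\end{lemma}
\begin{proof}
Replace each factor by the image of $G$ in it. Discard, one at a time, any
factor that $G$ meets trivially. Each remaining factor is torsion-free, and is
either admissible or infinite cyclic. So
$G\subset\Gamma_1\times\dots\times\Gamma_n\times\Z^k$, and $G\cap\Z^k$ has
finite index in $\Z^k$. The elements of $G$ whose last coordinate lies in
$G\cap\Z^k$ form a finite-index subgroup $P\times(G\cap\Z^k)$, where
$P=G\cap\prod_i\Gamma_i$. The image of $P$ in $\Gamma_i$ has finite index, so
it is admissible.
\end{proof}

\begin{corollary}\label{Two factors}
Theorem~\ref{C} holds.
\end{corollary}
\begin{proof}
For a subgroup of $F_2\times F_2$, the proof of lemma~\ref{Reduction} gives
$n+k\leq2$. If $n\leq1$ then $P$ is trivial or free, and the subgroup is
measure equivalent to one of the six groups listed.
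Theorem~\ref{Classification} distinguishes these from each other and from the
groups with $n=2$. If $n=2$ then the subgroup equals $P$. In this case the
maps $Q\to Q_i$ are isomorphisms, so condition (2) says just that $Q\me Q'$.
\end{proof}

\subsection{Orbit equivalence}
Two infinite groups have orbit equivalent free ergodic
probability-measure-preserving actions if and only if they have an ergodic
coupling of index one~\cite{Fur11}. So the next theorem classifies fibre
products with finitely generated factors up to orbit equivalence.

\begin{theorem}\label{Indices}
Let $P=\Gamma_1\times_Q\Gamma_2$ and $P'=\Gamma_1'\times_{Q'}\Gamma_2'$ be
full subdirect products of finitely generated groups that are measure
equivalent to $F_2$. The indices of the ergodic couplings of $P$ and $P'$ are
exactly the numbers
\[
\frac{\beta(\Gamma_1)\,\beta(\Gamma_2)}{\beta(\Gamma_1')\,\beta(\Gamma_2')}
\cdot\frac1{\iota(\Omega)},
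\]
where $\Omega$ runs over the ergodic couplings of $Q$ and $Q'$.
\end{theorem}
\begin{proof}
Consider ergodic couplings $\Sigma$, $\Sigma_1$, $\Sigma_2$ and $\Omega$ of
the four pairs of groups, such that $\Sigma$ lies over $\Sigma_1$ and
$\Sigma_2$, and $\Sigma_2$ lies over $\Omega$. Every $\Omega$ occurs in such a
diagram, by theorem~\ref{Lifting} and lemmas~\ref{Fibres}
and~\ref{Fibre product}. By proposition~\ref{Rigidity} and
lemma~\ref{Descent}, so does every $\Sigma$, after we reorder the factors and
replace $\Sigma$ by an ergodic component of its product with a probability
space. This replacement does not change the index.

Gaboriau's theorem~\cite{Gab02} gives
$\iota(\Sigma_i)=\beta(\Gamma_i)/\beta(\Gamma_i')$. So it suffices to show
that
\[
\iota(\Sigma)/\iota(\Sigma_1)=\iota(\Sigma_2)/\iota(\Omega).
\]
The group $N_2$ is the kernel both of $P\to\Gamma_1$ and of $\Gamma_2\to Q$.
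Let $V\subset\Sigma$ be the pre-image of a subset of $\Sigma_1$ of finite
positive measure. By lemma~\ref{Fibres}, the left side equals
$m(V/N_2)/m(V/N_2')$. The measure on $V$ pushes forward to a measure on
$\Sigma_2$ with an $(N_2\times N_2')$-invariant density $f$. So this ratio is
also $\int_{\Sigma_2/N_2}f\big/\int_{\Sigma_2/N_2'}f$, which equals the right
side by lemma~\ref{Fibres}(3).
\end{proof}

For example, every self-coupling of $Q=\mathrm{SL}(3,\Z)$ has index
one~\cite{Fur99}. So the groups $F_r\times_QF_r$ are all measure equivalent,
and two of them are orbit equivalent exactly when they have the same $r$.

\section{The case of arbitrary residually free groups}\label{Limit}
\noindent Let $G$ be a finitely generated residually free group. Embed it in a
product of limit groups, and split each abelian factor into copies of $\Z$.
The proof of lemma~\ref{Reduction} then shows that $G$ is virtually
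$P\times\Z^k$, where $P$ is a full subdirect product of non-abelian limit
groups. Limit groups are hyperbolic relative to abelian
subgroups~\cite{Ali,Dah}, and so belong to $\mathcal S$~\cite{Oza}. A
non-trivial normal subgroup of a non-abelian limit group is non-abelian and
residually free, hence non-amenable. Thus proposition~\ref{Rigidity} applies,
and the conditions of theorem~\ref{Classification} are necessary for measure
equivalence of arbitrary finitely generated residually free groups.

Our proof that they are sufficient needs the factors to be treeable.
Gaboriau~\cite{Gab05} asked whether all limit groups are measure equivalent to
free groups, and we do not answer that question here. (Its analogue for von
Neumann algebras was recently settled by Grabowski and Wirth~\cite{GW}.) A
positive answer would make every non-abelian limit group admissible.
Theorem~\ref{Classification} would then apply, as it stands, to all finitely
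generated residually free groups, and its condition~(1) would hold
automatically.

\end{document}
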